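# THE HEEGAARD GENUS OF FINITE COVERS OF HYPERBOLIC 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Gluing and covering are two basic ways of making new 3-manifolds from old, and for each one may ask how much Heegaard genus can be lost. For gluing along an incompressible surface, the loss is controlled by inequalities of Johannson [10] and Schultens [21]. Lackenby [13] found an exact formula when the gluing is sufficiently complicated. This paper treats the same question for coverings. We show that a hyperbolic 3-manifold with large Heegaard genus has no finite cover with small Heegaard genus, whatever the degree. We write $g(M)$ for the Heegaard genus of $M$.

**Main Theorem.** *There is a universal constant $k$ with the following property. Let $M$ be a closed orientable hyperbolic 3-manifold, and let $\tilde M$ be any connected finite-sheeted cover of $M$. Then*
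$$g(M)\le k\, g(\tilde M)^2 .$$
*Furthermore, if $M$ is non-Haken, or if some minimal genus Heegaard splitting of $\tilde M$ is strongly irreducible, then*
$$g(M)\le k\, g(\tilde M).$$

Recall that a Heegaard surface is *strongly irreducible* if it has compressing discs on both sides, and every such disc on one side meets every such disc on the other. A Heegaard surface for $M$ lifts to one for $\tilde M$. So, if the cover has degree $d$, there is an elementary inequality in the opposite direction:
$$g(\tilde M)-1\le d\,(g(M)-1).$$

The genus can fall in a cover, as examples going back to Reid [15] show. Shalen's survey [23] raises the question of how far it can fall. The lower bounds on $g(\tilde M)$ due to Lackenby [14] and to Bachman, Cooper and White [2] are in terms of geometric quantities, and do not involve $g(M)$. The closest earlier result is that of Rieck and Rubinstein [16]. They proved that
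$$g(M)\le 4g(\Sigma)-3$$
when $d=2$ and $\Sigma$ is a strongly irreducible Heegaard surface for $\tilde M$. Also, $\pi_1(M)$ has rank at most $g(\tilde M)+\log_2 d$, and so a theorem of Biringer and Souto [3] bounds $g(M)$ in terms of $g(\tilde M)$, $d$ and the injectivity radius of $M$. We know of no earlier bound that depends on $g(\tilde M)$ alone.

The proof begins as in [13], by replacing a Heegaard surface for $\tilde M$ with incompressible and strongly irreducible surfaces of small area. Their images in $M$ lie, roughly speaking, in a submanifold with few handles. The difficulty is that the rest of $M$ may be badly knotted. We overcome this by catching each strongly irreducible surface at the right moment of an isotopy. The rest of $M$ can then be absorbed by compressions. Choosing such a moment is in the spirit of the sweepout arguments of Rubinstein and Scharlemann [17]. Compressing the boundary of a submanifold to both sides is familiar from Fox re-embedding; see [19].

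## 2. Proof of the main theorem

Let $p\colon\tilde M\to M$ be the covering, and let $g=g(\tilde M)$. The letter $c$ stands for a universal constant, which may change from line to line. A *lift* of a connected set is a component of its inverse image.

Untelescope a minimal genus splitting of $\tilde M$, as in [18] and Section 2 of [13]. This gives a closed orientable incompressible surface $F\subset\tilde M$, possibly empty and without sphere components. We call the components of $\tilde M$ cut along $F$ *blocks*. The following hold:

- each block $B$ is a product or has a strongly irreducible Heegaard surface $\Sigma_B$;
- each component of $F$ has genus at most $g$;
- the number $\kappa=|\chi(F)|+\sum_B|\chi(\Sigma_B)|$ is at most $(2g-2)^2$.

If the splitting is strongly irreducible, then $F$ is empty. Whenever $F$ is empty, $\kappa=2g-2$. We will show that
$$g(M)\le c\,\kappa. \tag{1}$$
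Call a block *substantial* if it is not an $I$-bundle over a closed surface. We will use several times the fact that a compact orientable irreducible 3-manifold is such an $I$-bundle if its fundamental group contains a closed surface group of positive genus with finite index [9, Chapter 10].

### Counting handles

Let $K$ be a compact orientable 3-manifold, possibly disconnected. Let $h(K)$ be the least number of 1-handles in a handle decomposition of $K$. Thus $h(M)=g(M)$. The sum $g(\partial K)$ of the genera of the boundary components is at most $h(K)$.

Let $Y$ be a compact 3-dimensional submanifold of a 3-manifold, and let $\Delta$ be a disc with $\Delta\cap\partial Y=\partial\Delta$. *Surgery* on $Y$ along $\Delta$ removes a thin neighbourhood of $\Delta$ if $\Delta\subset Y$, and adds one otherwise. We call these a *cut* and an *attachment* respectively. The surgery is *trivial* if $\partial\Delta$ bounds a disc in $\partial Y$. Surgery does not increase $g(\partial Y)$, and any sequence of non-trivial surgeries terminates.

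To *puncture* a manifold is to remove finitely many open balls, possibly none.

**Lemma 1.** *Let $K$ be a compact 3-dimensional submanifold of $M$, and let $U$ be the closure of a component of $M-K$.*

*(i) Surgery on $K$ does not increase $h(K)$.*

*(ii) If $U$ is a punctured ball, then $h(K\cup U)\le h(K)$. If $U$ is a punctured $I$-bundle over a closed surface, then $h(K\cup U)\le h(K)+1$.*

*Proof.* An attachment adds only a 2-handle. Suppose that $K'$ is obtained by cutting along $\Delta$. Attach a 2-handle to $K$ abstractly along $\partial\Delta$. This does not increase $h$. The result is obtained from $K'$ by taking the connected sum of two components, or by adding an $S^2\times S^1$ summand. By Haken's lemma, in the form given in [6], $h$ is additive under connected sum. Hence $h(K')\le h(K)$.

For (ii), note that a 1-handle joining distinct components does not increase $h$, as it can be cancelled with a 0-handle. Every sphere in $M$ separates. So we may join the sphere components of $\partial U$ to the rest of $\partial U$, or to each other, by 1-handles of this kind. To fill a punctured ball, it remains to add a 3-handle. To fill a punctured $I$-bundle, it remains to add one 1-handle along a fibre, and then 2-handles and a 3-handle. $\square$

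### Surgery near a strongly irreducible surface

Fix a substantial block $B$, and let $\pi\colon Q\to M$ be the cover corresponding to $\pi_1(B)$. For $K\subset M$, write $\hat K=\pi^{-1}(K)$.

If $F$ is empty, then $Q=B=\tilde M$. Otherwise, $\pi_1(B)$ is not virtually a surface group. Bonahon's theorem [4] and the covering theorem of Thurston and Canary [5] then imply that $Q$ is convex cocompact and homeomorphic to the interior of $B$. In either case, we identify $B$ with a compact core $C$ of $Q$ whose complement is a product. Write $C=V\cup_\Sigma W$, where $\Sigma=\Sigma_B$.

Let $\mathcal D$ and $\mathcal E$ be collections of disjoint compressing discs for $\Sigma$ in $V$ and $W$ respectively. Take a regular neighbourhood of $\Sigma\cup\mathcal D\cup\mathcal E$, and fill each sphere in its boundary with a ball. When $\mathcal D$ and $\mathcal E$ are both non-empty, we call the result, or anything isotopic to it, a *slab*. For example, $C$ is a slab.

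A slab has $\Sigma$ as a strongly irreducible Heegaard surface. So, by the theorem of Casson and Gordon [6], it is irreducible and its boundary does not compress into it. Also, its fundamental group surjects onto $\pi_1(Q)$.

Let $V(\mathcal D)$ be the result of cutting $V$ along $\mathcal D$ and discarding any balls. Here $\mathcal D$ may be empty.

Suppose that a ball $\beta$ has boundary disjoint from $\partial Y$, and contains only sphere components of $\partial Y$. We can remove these spheres by replacing $Y$ with $Y\cup\beta$ or $Y-\beta$. Call this an *erasure*. We say that $Y$ equals $X$ *up to balls* if erasures turn $Y$ into a submanifold isotopic to $X$.

**Lemma 2.** *Let $Y$ be obtained from $Y_*$ by surgeries and erasures in $Q$.*

*(i) If $Y_*$ is a slab up to balls, then so is $Y$.*

*(ii) If $Y_*$ is isotopic to $V$, then either $Y$ is a slab up to balls, or each component of $Y$ is a punctured compression body.*

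*(iii) In both cases, a ball whose boundary misses $\partial Y$ contains only sphere components of $\partial Y$.*

*Proof.* Let $X$ be a slab or some $V(\mathcal D)$. Cutting $Q$ along $\partial X$ gives products, and slabs and compression bodies with product ends possibly added. These are irreducible. Hence any sphere disjoint from $\partial X$ bounds a ball disjoint from $\partial X$.

Suppose that $Y$ equals $X$ up to balls. It follows that (iii) holds for $Y$. It also follows that, after an erasure or a trivial surgery, $Y$ still equals $X$ up to balls. A non-trivial surgery is along a compressing disc for $\partial X$, and there are three cases.

If $X$ is a slab, the disc lies outside $X$. The surgery enlarges $\mathcal D$ or $\mathcal E$, and we again have a slab.

If $X=V(\mathcal D)$ and the surgery is a cut, it enlarges $\mathcal D$.

If $X=V(\mathcal D)$ and the surgery is an attachment, then $\mathcal D$ is empty. For otherwise the disc would compress the boundary of the slab formed from $W$ and $\mathcal D$ into that slab. So the result is $V$ with a 2-handle attached, which is a slab up to balls.

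Finally, cuts, trivial attachments and erasures preserve the property that each component is a punctured compression body. $\square$

The same reasoning applies to a product neighbourhood of a component of $F$ in $\tilde M$. There every surgery is trivial, (iii) holds, and the submanifold never changes up to balls.

### Surfaces of small area

The thick part of a hyperbolic 3-manifold has uniformly bounded geometry. So, by the method of Jørgensen and Thurston (see [24] and [12]), there are universal constants $r$ and $m$ with the following property. The manifold $M$ is the union of some disjoint solid tori, called *tubes*, and a triangulation of their exterior such that

- each tetrahedron has diameter less than $r$;
- the injectivity radius is at least $10r$ at each point of a tetrahedron;
- each ball of radius $10r$ meets at most $m$ tetrahedra.

Choose a point $x_\tau$ in each tetrahedron $\tau$. Write $\beta(x,\rho)$ for the ball of radius $\rho$ about $x$, and let $v$ be the volume of a hyperbolic ball of radius $r$.

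Extend the triangulation over the tubes. If $A$ is a union of $|A|$ tetrahedra and tubes, let $\nu(A)$ be its second derived neighbourhood. Here and below, tetrahedra inside the tubes are not counted. We can build $\nu(A)$ using one 1-handle for each tube and at most one for each edge of its tetrahedra. So
$$h(\nu(A))\le 6|A|. \tag{2}$$

In the next lemma, $Y$ is a smooth submanifold of $Q$ isotopic to $V$ or to $C$. We also allow $Y$ to be a product neighbourhood of a component of $F$, and in that case $Q=\tilde M$. Given $\delta>0$, call a tetrahedron $\tau$ *heavy* if the part of $\partial Y$ in $\pi^{-1}(\beta(x_\tau,5r))$ has area at least $\delta$. Otherwise call it *light*.

**Lemma 3.** *There is a universal $\delta>0$ for which the following holds. There are a submanifold $Y'$, obtained from $Y$ by surgeries and erasures, and a set $A\subset M$ such that*

*(i) $A$ consists of the heavy tetrahedra, the tubes that meet them, and possibly further tubes, and $|A|\le c\,(\operatorname{area}(\partial Y)+g(\partial Y))$;*

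*(ii) $\partial Y'\subset\hat A$;*

*(iii) if $\tau$ is light and $\pi(x)=x_\tau$, then $\beta(x,r)$ misses $\partial Y'$, and the part of it where $Y$ and $Y'$ differ has volume less than $v/4$.*

*Proof.* There are at most $m\operatorname{area}(\partial Y)/\delta$ heavy tetrahedra, and each meets at most four tubes.

Consider the points $x$ over the $x_\tau$, with $\tau$ light, for which $\beta(x,5r)$ meets $\partial Y$. There are finitely many, and we treat them one at a time. We will arrange that the current boundary surface always has area at most $2\delta$ in each such ball.

By the coarea formula, there is $\rho\in[3r,4r]$ such that the sphere $\partial\beta(x,\rho)$ meets the surface transversely in curves of total length at most $2\delta/r$. Each curve bounds a small disc on this sphere. Surger along these discs, innermost first. Then erase the components that lie inside the sphere, as Lemma 2(iii) permits. The surface now misses $\beta(x,3r)$.

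This step adds area at most $c\delta^2$. The new pieces of surface lie within $c\delta$ of the old surface. By the isoperimetric inequality, the step changes the submanifold by volume at most $c\delta^{3/2}$. Any one ball $\beta(x,5r)$ is affected by at most $m$ steps. So, for a small universal $\delta$, the area bound persists, the surface never re-enters $\beta(x,r)$ once $x$ has been treated, and the total change of volume there is less than $v/4$. The same estimates apply to the points $x$ that needed no treatment. This gives (iii).

Now let $T$ be a tube that meets no heavy tetrahedron. The surface misses the inverse image of $\partial T$. If some lift of $T$ contains a component of the surface other than a sphere, include $T$ in $A$. This happens for at most $g(\partial Y)$ tubes. Otherwise, erase the spheres in the lifts of $T$. This is possible within those lifts, since they are irreducible, and it does not affect (iii). Then (i) and (ii) hold. $\square$

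### Sweeping out a block

We need the min-max theorem of Simon and Smith, with Ketover's genus bound ([11]; see also [7, Section 2]). The statement is as follows.

Let $\Sigma_t$, $0\le t\le1$, be a smooth family of embedded closed connected orientable surfaces of genus $\gamma$ in a closed orientable Riemannian 3-manifold. Let $w$ be the infimum of $\max_t\operatorname{area}(\Psi_t(\Sigma_t))$, over all smooth families of diffeomorphisms $\Psi_t$ with $\Psi_0=\Psi_1=\mathrm{id}$. Suppose that $w$ exceeds the areas of $\Sigma_0$ and $\Sigma_1$. Then $w=\sum_j n_j\operatorname{area}(\Gamma_j)$, where the $\Gamma_j$ are closed embedded minimal surfaces, the $n_j$ are positive integers, and
$$\sum_{\Gamma_j\ \text{orientable}} n_j\,g(\Gamma_j)+\frac12\sum_{\Gamma_j\ \text{non-orientable}} n_j\,(g(\Gamma_j)-1)\le\gamma .$$
The genus of a non-orientable surface is its number of cross-caps.

In a hyperbolic manifold, the Gauss equation gives $\operatorname{area}(\Gamma_j)\le-2\pi\chi(\Gamma_j)$. Hence
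$$w\le\max\{\operatorname{area}(\Sigma_0),\ \operatorname{area}(\Sigma_1),\ 4\pi\gamma\}. \tag{3}$$

**Lemma 4.** *For a suitable choice of the core $C$, there are submanifolds $Y_0=\emptyset,\ Y_1,\dots,Y_{s-1},\ Y_s=C$ of $Q$ with the following properties. Each of $Y_1,\dots,Y_{s-1}$ is isotopic to $V$. Each $\partial Y_i$ has area at most $c|\chi(\Sigma)|$. The symmetric difference of $Y_i$ and $Y_{i+1}$ has volume less than $v/2$.*

*Proof.* Suppose first that $\partial B\neq\emptyset$. The boundary of the convex core of $Q$ has area $2\pi|\chi(\partial B)|\le4\pi|\chi(\Sigma)|$. Let $C'$ be a smooth convex neighbourhood of the convex core, so close to it that $\partial C'$ has area at most $c|\chi(\Sigma)|$. Let $C$ be a very small metric neighbourhood of $C'$.

Shorten the geodesic rays normal to $\partial C'$ so that they fit inside $C$. Since $C'$ is convex, this gives a 1-Lipschitz diffeomorphism $\phi$ from $Q$ to the interior of $C$ which is the identity on $C'$.

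Let $\Sigma_0\subset C'$ be a copy of $\Sigma$ very close to a spine of $V$. Here a spine consists of the negative boundary of $V$, placed on $\partial C'$, together with a graph. Let $\Sigma_1$ be similarly close to a spine of $W$. We may arrange that both have area at most $c|\chi(\Sigma)|$. We may also arrange that the $V$ side of $\Sigma_0$ in $C$, and the $W$ side of $\Sigma_1$ in $C$, have volume less than $v/2$. Join them by an isotopy $\Sigma_t$ in $C'$.

By Agol's theorem [1], $\pi_1(B)$ is separable in $\pi_1(M)$. So, by Scott's criterion [22], $C$ embeds in a finite cover $M'$ of $M$ that is covered by $Q$. Apply (3) in $M'$. We obtain a family $\Psi_t$ such that every $\Psi_t(\Sigma_t)$ has area at most $c|\chi(\Sigma)|$.

Lift $\Psi_t$ to $Q$, starting at the identity. The loop traced by a point under $\Psi_t$ is central in $\pi_1(M')$, and is therefore trivial. So the lifted family also ends at the identity. Composing with $\phi$, we obtain an isotopy from $\Sigma_0$ to $\Sigma_1$ in the interior of $C$, with the same area bound. Let $Y_1,\dots,Y_{s-1}$ be the $V$ sides in $C$ of these surfaces, at a sufficiently fine sequence of times from $0$ to $1$.

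If $\partial B=\emptyset$, take $C=C'=M'=Q$ and omit $\phi$. $\square$

### Choosing the moment

Apply Lemma 3 to each $Y_i$, to obtain $Y_i'$ and $A_i$. For $i=0$, both are empty. Each lift of a component of $M-\nu(A_i)$ misses $\partial Y_i'$, and so lies inside $Y_i'$ or outside it. Let $R_i$ be the union of $\nu(A_i)$ and those components of $M-\nu(A_i)$ that have at least one lift inside $Y_i'$. Then
$$Y_i'\subset\hat R_i .$$

Say that $i$ is *late* if $\hat R_i$ contains a submanifold that is a slab up to balls. Since $R_0$ is empty, $0$ is not late. Since $C$ is a slab, Lemma 2(i) shows that $s$ is late. So there is an index $a$ such that $a$ is not late and $a+1$ is late. Write
$$R_B^-=R_a,\qquad R_B^+=R_{a+1},\qquad A_B=A_a\cup A_{a+1}.$$
We make this construction for each substantial block $B$.

Next let $S$ be a component of $F$. By theorems of Schoen and Yau [20] and Freedman, Hass and Scott [8], it is homotopic to an embedded surface of area at most $2\pi|\chi(S)|+1$. Apply Lemma 3 to a thin product neighbourhood of this surface. We obtain a set $A_S$ with $|A_S|\le c|\chi(S)|$, such that $p^{-1}(A_S)$ contains a surface homotopic to $S$.

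Let $A$ be the union of all the $A_B$ and $A_S$, and set
$$K_0=\nu(A),\qquad K_1=K_0\cup\bigcup_B R_B^- .$$
By Lemmas 3 and 4 and inequality (2),
$$h(K_0)\le c\,\kappa. \tag{4}$$

**Claim 1.** *For each substantial block $B$, we have $R_B^+\subset K_1$.*

Let $U$ be a component of $M-K_0$ that lies in $R_{a+1}$. It has a lift inside $Y'_{a+1}$. It also contains the barycentre of a tetrahedron $\tau$ that is not in $A$. This is because any tube meeting a tetrahedron of $A$ is itself in $A$. So $\tau$ is light for both $Y_a$ and $Y_{a+1}$.

Take the corresponding lift of $\tau$, and let $x$ be its point over $x_\tau$. Then $\beta(x,r)\subset Y'_{a+1}$. By Lemma 3(iii), more than three quarters of this ball lies in $Y_{a+1}$. So more than a quarter of it lies in $Y_a$. Applying Lemma 3(iii) again, we see that $\beta(x,r)\subset Y'_a$. Hence $U\subset R_a$, which proves the claim.

**Claim 2.** *We have $h(K_1)\le 2h(K_0)$.*

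Each $R_B^-$ has its boundary in $K_0$. So every component of $M-K_0$ either lies in $R_B^-$ or misses it. We add the sets $R_B^-$ to $K_0$ one at a time. Let $K$ be the union so far, let $R=R_B^-=R_a$ be the next one, and let $U$ be the closure of $R-K$. We will show that
$$h(K\cup U)\le h(K)+g(\partial U). \tag{5}$$
The surfaces $\partial U$ that occur at the various stages consist of distinct components of $\partial K_0$. So, summing (5) gives $h(K_1)\le h(K_0)+g(\partial K_0)$, and the claim follows.

We may assume that $U\ne\emptyset$, so that $0<a<s$. Perform non-trivial surgeries on $U$, along discs in the interior of $R$, for as long as possible. At each step, change $K$ so that $K\cup U$ stays the same. Since $R\subset K\cup U$, each step is also a surgery on $K$. By Lemma 1, it does not increase $h(K)$. Nor does it increase $g(\partial U)$.

Throughout this process, we keep a submanifold $Y\subset\hat R$ with the following properties:

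- $Y$ is obtained from $Y_a'$ by surgeries;
- $\partial Y$ is disjoint from $\hat U$;
- each component of $U$ has a lift inside $Y$.

At the start, $Y=Y_a'$ will do. When $U$ is cut, $Y$ need not change. Suppose that $U$ is enlarged by an attachment along a disc $E$. Then $\partial Y$ meets $\hat E$ in finitely many circles, which lie in the interiors of the lifts of $E$. Remove them by surgering $Y$ along innermost subdiscs of $\hat E$. These subdiscs lie in $\hat R$ and miss $\hat U$, and so the three properties are preserved.

Since $a$ is not late, $Y$ is never a slab up to balls. So, by Lemma 2(ii), its components are always punctured compression bodies.

When the process stops, each component of $\partial U$ is a sphere or is $\pi_1$-injective in $R$, by the loop theorem. Let $U_0$ be a component of $U$, and let $U_0'$ be a lift of it inside $Y$. Then $U_0'$ is compact, and each of its boundary components is a sphere or is $\pi_1$-injective in $Y$.

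A compression body is irreducible, and any closed incompressible surface in it is parallel to a negative boundary component. Hence $U_0'$ is a punctured ball, or a punctured product of a closed surface and an interval. It finitely covers $U_0$. So $U_0$ is a punctured ball or a punctured $I$-bundle. At most $g(\partial U)$ components are of the second kind. Lemma 1(ii) now gives (5), and the claim is proved.

**Claim 3.** *There is a submanifold $K_2\subset M$ with $h(K_2)\le h(K_1)$ whose boundary is incompressible in $M$ and has no sphere components. It has the following property. For each substantial block $B$ and each component $S$ of $F$, each of the groups $p_*\pi_1(B)$ and $p_*\pi_1(S)$ is conjugate into the fundamental group of some component of $K_2$.*

Start with $K=K_1$, and perform non-trivial surgeries in $M$ for as long as possible. By Lemma 1, $h(K)$ does not increase.

The map $p|_S$ is homotopic into $K_1$, and is $\pi_1$-injective. A closed surface group of positive genus is freely indecomposable and not cyclic. So $p|_S$ remains homotopic into $K$ after each cut, and clearly also after each attachment.

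Now fix $B$, and work in its cover $Q$. By Claim 1, the interior of $\hat K_1$ contains a submanifold $Y$ that is a slab up to balls. We check that this property of $K$ persists. It does so under an attachment. Suppose that $K$ is cut along a disc $E$. Surger $Y$ along innermost subdiscs of $\hat E$ until $\partial Y$ misses $\hat E$. Then $Y$ itself misses $\hat E$, because $\partial\hat E$ lies outside $Y$. By Lemma 2(i), $Y$ is still a slab up to balls. Therefore, at every stage, some component of $K$ carries a conjugate of $p_*\pi_1(B)$.

When the process stops, each component of $\partial K$ is a sphere or is incompressible in $M$. The spheres bound balls that miss the incompressible components. Erase them, and let $K_2$ be the result. This only adds 3-handles and deletes components that lie in balls. So it does not increase $h$, and it does not delete any of the components just found. This proves the claim.

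**Claim 4.** *The closure $U$ of each component of $M-K_2$ is an $I$-bundle over a closed surface.*

Shrink each substantial block slightly, so that it misses $F$. The components of $K_2$ are aspherical and $\pi_1$-injective. So, by Claim 3, $p$ is homotopic to a map $f$ that sends $F$ and the shrunken blocks into the interior of $K_2$. What is left of $\tilde M$, cut along $F$, is a collection of $I$-bundles $P_j$ over closed surfaces. Their boundaries map into the interior of $K_2$.

The degree of $f$ is non-zero, and it is the sum of the degrees with which the $P_j$ map over $U$. So some $P_j$ maps over $U$ with non-zero degree.

Since $\partial U$ is incompressible, we may homotope $f|_{P_j}$, relative to $\partial P_j$, so that the inverse image of $\partial U$ is a closed two-sided incompressible surface without sphere components. Such a surface in an $I$-bundle consists of boundary-parallel components. Hence each component of the inverse image of $U$ in $P_j$ is an $I$-bundle.

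One of these maps to $U$ with non-zero degree. Its fundamental group therefore has finite index image in $\pi_1(U)$. It also injects, because $f$ is $\pi_1$-injective. So $\pi_1(U)$ is virtually a closed surface group, and the claim follows.

There are at most $g(\partial K_2)\le h(K_2)$ of these $I$-bundles. So Lemma 1(ii), Claims 2 and 3, and (4) give
$$g(M)=h(M)\le 2h(K_2)\le 2h(K_1)\le 4h(K_0)\le c\,\kappa .$$
This is (1). It proves the quadratic bound, and also the linear bound when $F$ is empty.

It remains to treat the case where $M$ is non-Haken and $F$ is non-empty. Choose one component $S$ of $F$, and apply the process of Claim 3 to $\nu(A_S)$ alone. The resulting submanifold $K_2$ is non-empty, and its boundary is incompressible. So $K_2=M$. Hence
$$g(M)\le h(\nu(A_S))\le c|\chi(S)|\le c\,g.$$
This completes the proof of the main theorem. $\square$

## 3. Generalisations

The proof of (1) never used the fact that $F$ came from a minimal genus splitting. Nor did it use a Heegaard surface in any block that is an $I$-bundle. So it establishes the following.

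**Theorem.** *There is a universal constant $k'$ with the following property. Let $M$ and $\tilde M$ be as in the main theorem. Let $F$ be a closed orientable incompressible surface in $\tilde M$, possibly empty or disconnected, with no sphere components. Suppose that each component $B$ of $\tilde M$ cut along $F$, other than the $I$-bundles, has a strongly irreducible Heegaard surface $\Sigma_B$. Then*
$$g(M)\le k'\Big(|\chi(F)|+\sum_B|\chi(\Sigma_B)|\Big).$$

Taking $F$ to be empty, or to be a fibre, gives two linear estimates.

**Corollary.** *Suppose that some finite cover of a closed orientable hyperbolic 3-manifold $M$ has a strongly irreducible Heegaard surface of genus $\gamma$, or fibres over the circle with fibre of genus $\gamma$. Then $g(M)\le 2k'\gamma$.*

The main theorem also transfers any lower bound on Heegaard genus to all finite covers at once. For example, consider the closed hyperbolic manifolds of [13]. They are obtained by gluing simple 3-manifolds $M_1$ and $M_2$ along a surface $S$, using a sufficiently high power of a pseudo-Anosov map. Their Heegaard genus is $g(M_1)+g(M_2)-g(S)$. So every finite cover of such a manifold has Heegaard genus at least
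$$\sqrt{\big(g(M_1)+g(M_2)-g(S)\big)/k}.$$

There is a consequence for symmetries too. Suppose that a finite group acts freely, by orientation-preserving isometries, on a closed orientable hyperbolic 3-manifold of Heegaard genus $g$. The group is a quotient of the fundamental group of the orbit space. So it can be generated by at most $kg^2$ elements.

We have not proved a linear bound in all cases. The square arises in only one place, the estimate $\kappa\le(2g-2)^2$. Each block is charged an amount proportional to the genus of $\Sigma_B$, although it may contribute only a few handles to the splitting of $\tilde M$. A linear bound would follow if the cost of a block could be made proportional to its number of handles. We have also not treated cusped or non-hyperbolic manifolds. Our proof of Lemma 4 uses the area bound (3) in a closed hyperbolic manifold, and an extension along these lines would need a substitute for it.
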